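# The sharp Hölder threshold for SDEs with additive Lévy noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX_t=b(t,X_t)\,dt+dZ_t$, where $Z$ is any Lévy process whose exponent satisfies $\operatorname{Re}\psi(\xi)\gtrsim|\xi|^\alpha$ at infinity. No upper bound on the Lévy measure is assumed. For $b\in L^q_tC^\beta_x$ we prove strong existence and path-by-path uniqueness when $\beta\ge 1-\alpha+\alpha/\min(q,2)$. This includes the endpoint $\beta=1-\alpha/2$ and the scaling-critical spaces with $1<q\le2$. When the inequality is strict, the solutions form a $C^1$ flow. For non-degenerate symmetric stable noise in dimension $d\ge2$, the condition is also necessary: in particular, we construct a time-independent drift, Hölder continuous of every order below $1-\alpha/2$, for which there is no strong solution.

## 1. Introduction

Let $Z$ be a càdlàg Lévy process in $\mathbb R^d$ with $\mathbb E e^{i\xi\cdot Z_t}=e^{-t\psi(\xi)}$ and Lévy measure $\nu$. We consider
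$$
X_t=x+\int_s^t b(r,X_r)\,dr+Z_t-Z_s,\qquad s\le t\le 1. \tag{1}
$$
For $\beta\in(0,1)$, let $C^\beta$ be the space of bounded $\beta$-Hölder functions on $\mathbb R^d$. We write $b\in L^qC^\beta$ if $b$ is Borel and $t\mapsto\|b(t,\cdot)\|_{C^\beta}$ belongs to $L^q(0,1)$. For $\alpha\in(0,2]$ and $q\in(1,\infty]$, put
$$
\beta_*=\beta_*(\alpha,q)=1-\alpha+\frac{\alpha}{\min(q,2)} .
$$
Thus $\beta_*=1-\alpha/2$ for $q\ge2$.

### 1.1. Previously known results

**Well-posedness.**

- Priola [P1] proved pathwise uniqueness for non-degenerate symmetric $\alpha$-stable noise with $\alpha\in[1,2)$ and $b\in C^\beta$, $\beta>1-\alpha/2$.
- Chen, Song and Zhang [CSZ, Theorem 1.2] obtained strong well-posedness and a $C^1$ flow for $\alpha\in(0,2)$ and $b\in L^\infty C^\beta$. They assume a semigroup gradient estimate of order $\alpha$, the upper bound $\int_{|z|\le1}|z|^{2\gamma_0}\nu(dz)<\infty$, and $\beta>\gamma_0+(1-\alpha)/\delta_0$. Here $\delta_0\in(0,1]$ is a parameter of the gradient estimate, taken to be $1$ if $\alpha>1$.
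- Chen, Zhang and Zhao [CZZ] treated non-degenerate $\alpha$-stable-like noise, including cylindrical and multiplicative noise, for $\beta>1-\alpha/2$. Song and Xie [SX] treated Besov drifts under the same strict inequality.
- Priola [P2] proved path-by-path uniqueness for stable-type noise and $\beta>1-\alpha/2$.
- Tian and Wei [TW] proved pathwise and path-by-path uniqueness for rotationally invariant stable noise and $b\in L^qC^\beta$ with $\beta>\beta_*$. For Brownian noise in this range, see [GG].

**Counterexamples.**

- Uniqueness can fail below the scaling threshold $1-\alpha+\alpha/q$; see [TTW, GG, TW].
- Hess-Childs and Rowan [HR] recently proved sharp pathwise non-uniqueness results for Brownian and fractional Brownian noise. Their drifts depend on time, and their theorems require Hölder continuous noise paths.

For stable noise, $d\geq2$ and $b\in L^\infty C^\beta$, these results leave the whole range $(1-\alpha)^+<\beta\le1-\alpha/2$ undecided.

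### 1.2. New results

For well-posedness, our only assumption on the noise is that, for some $c_0,C_0>0$,
$$
\operatorname{Re}\psi(\xi)\ge c_0|\xi|^\alpha-C_0\qquad\text{for all }\xi\in\mathbb R^d. \tag{H}
$$

**Theorem 1.** *Let $d\ge1$, $\alpha\in(0,2]$, $q\in(1,\infty]$ and $\beta\in(0,1)$. Assume (H), and let $b\in L^qC^\beta$.*

*(i) Suppose $\beta\ge\beta_*$. Almost surely, for all $(s,x)$ simultaneously, equation (1) has exactly one càdlàg solution $t\mapsto X_{s,t}(x)$. This solution is adapted to the augmented filtration of $Z$, and the maps $X_{s,t}$ form a flow of homeomorphisms. In particular, strong existence and pathwise uniqueness hold.*

*(ii) Suppose $\beta>\beta_*$. Almost surely, all $X_{s,t}$ are $C^1$ diffeomorphisms and $\nabla X_{0,t}(x)$ is continuous in $(t,x)$. For $0<\gamma<\beta-\beta_*$ and $1\le p<\infty$,*
$$
\sup_{Q}\ \mathbb E\sup_{t\le1}\|\nabla X_{0,t}\|^p_{C^\gamma(Q)}<\infty,
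$$
*where $Q$ ranges over the unit cubes of $\mathbb R^d$.*

A symmetric $\alpha$-stable process is called *non-degenerate* if $\psi(\xi)\ge c|\xi|^\alpha$ for some $c>0$.

**Theorem 2.** *Let $d\ge2$ and $\alpha\in(0,2)$, and let $Z$ be non-degenerate symmetric $\alpha$-stable. There is a time-independent, compactly supported drift*
$$
b\in C^\infty(\mathbb R^d\setminus\{0\})\cap\bigcap_{0<\beta<1-\alpha/2}C^\beta
$$
*such that (1) with $(s,x)=(0,0)$ has no strong solution on any interval $[0,T]$, $T>0$. Weak solutions exist, and pathwise uniqueness fails.*

If $Z$ is rotationally invariant, the weak solution in Theorem 2 is unique in law by [TW, Theorem 1.1(ii)].

**Corollary 3.** *Let $d$ and $Z$ be as in Theorem 2, and let $q\in(1,\infty]$ and $\beta\in(0,1)$.*

*(a) Pathwise uniqueness holds for every $b\in L^qC^\beta$ and every starting point if and only if $\beta\ge\beta_*$.*

*(b) For $q\ge2$, every $b\in L^qC^\beta$ generates a $C^1$ flow if and only if $\beta>1-\alpha/2$.*

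Theorem 1 goes beyond the results of §1.1 in two ways. It reaches the endpoint $\beta=\beta_*$, which they exclude even for rotationally invariant noise and time-independent drift. It also needs no upper bound or structural condition on $\nu$. For example, if $Z$ has independent symmetric stable coordinates with arbitrary indices $\alpha_1,\dots,\alpha_d$, then $b\in L^2C^{1-\min_i\alpha_i/2}$ suffices. Together with Theorem 2, it settles the undecided range. We do not treat multiplicative noise.

**Theorem 1(ii) contains the main theorem of [CSZ].** In [CSZ], $\nu$ dominates a Lévy measure $\nu_1$ up to a finite signed measure, and the semigroup of $\nu_1$ satisfies $\|\nabla T_tf\|_\infty\le Kt^{-1/\alpha}\|f\|_\infty$ for $t<1$. Taking $f(x)=\cos(\xi\cdot x)$ and $t=(eK/|\xi|)^\alpha$ gives (H). Their moment condition gives $\operatorname{Re}\psi(\xi)\le C(1+|\xi|^{2\gamma_0})$, so $\gamma_0\ge\alpha/2$. Hence their condition on $\beta$ implies $\beta>1-\alpha/2$.

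### 1.3. Method

We do not use Zvonkin's transform. Instead we apply an $L^2$ energy estimate to the linear system satisfied by moments of the derivatives of approximating flows. For Brownian noise this idea is due to Beck, Flandoli, Gubinelli and Maurelli [BFGM]; see also [LZ]. Littlewood–Paley energy estimates based on a lower bound for $\operatorname{Re}\psi$ appear in [CZZ].

At the endpoint our bounds diverge with the approximation parameter, but slowly enough to compare any solution with the approximating flows. Proving path-by-path uniqueness by comparison with a flow follows Shaposhnikov [Sh].

The counterexample uses alternating shears at many scales, as in [HR]. We place the shears in nested annuli, so that the transient process $Z$ itself switches them on in order.

Constants $c,C>0$ may change from line to line.

## 2. A moment estimate

In Sections 2 and 3 we work under the assumptions of Theorem 1(i). Since $L^q(0,1)\subset L^2(0,1)$ for $q\ge2$, we may assume $1<q\le2$. Put
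$$
\sigma=1-\beta_*=\alpha(1-1/q),\qquad \varepsilon=\beta-\beta_*\in[0,\beta],\qquad h(t)=1+\|b(t,\cdot)\|_{C^\beta},
$$
and
$$
\Lambda_n=1\ \text{ if }q<2,\qquad \Lambda_n=n+1\ \text{ if }q=2.
$$

Let $\Delta_j$, $j\ge0$, be the usual Littlewood–Paley blocks in $x$. Their multipliers are supported in $\mathcal C_0=\{|\xi|\le2\}$ and, for $j\ge1$, in $\mathcal C_j=\{2^{j-1}\le|\xi|\le2^{j+1}\}$. With $b^n=\sum_{j\le n}\Delta_jb$, we have
$$
\|\nabla^k\Delta_jb(t)\|_\infty\le C_kh(t)2^{j(k-\beta)}=C_kh(t)2^{j(\sigma+k-1-\varepsilon)},\qquad
\|(b-b^n)(t)\|_\infty\le Ch(t)2^{-n\beta}. \tag{2}
$$

Call a scalar- or tensor-valued function $V(t,x)$ **$n$-admissible** with constant $K$ if $V=\sum_{j=0}^nV_j$, where each $V_j$ is Borel, $V_j(t,\cdot)$ has Fourier support in $\mathcal C_j$, and
$$
\|V_j(t)\|_\infty\le Kh(t)2^{j\sigma}.
$$
This class is closed under linear combinations. A translation $V(t,x+\ell_t)$ is $n$-admissible with the same constant. By Bernstein's inequality, $\|\nabla^kV(t)\|_\infty\le C_{n,k}h(t)$ for every $k$.

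We use the unitary Fourier transform and write $\mathcal E(v)^2=\int|\xi|^\alpha|\hat v|^2d\xi$.

**Lemma 4.** *Let $V$ be an $n$-admissible $m\times m$ matrix field and let $v\in H^1(\mathbb R^d;\mathbb R^m)$. Then, with $C$ independent of $n$,*
$$
\Big|\int\langle V(t)v,v\rangle\,dx\Big|\le c_0\,\mathcal E(v)^2+C\Lambda_nh(t)^q\|v\|_2^2 .
$$

*Proof.* The term $V_0$ contributes at most $Kh\|v\|_2^2$.

For $j\ge1$, write $v=v_j^-+v_j^+$, where $\widehat{v_j^-}=\mathbf 1_{\{|\xi|<2^{j-3}\}}\hat v$. The integrable function $v_j^-\otimes v_j^-$ has Fourier support in $\{|\xi|\le2^{j-2}\}$, which is disjoint from $\mathcal C_j$. Hence $\int\langle V_jv_j^-,v_j^-\rangle=0$, and
$$
\Big|\int\langle V_jv,v\rangle\Big|\le2Kh\,2^{j\sigma}\|v\|_2\|v_j^+\|_2 .
$$
By Plancherel's theorem, $\sum_j2^{j\alpha}\|v_j^+\|_2^2\le C\mathcal E(v)^2$.

If $q=2$, then $\sigma=\alpha/2$, and Cauchy–Schwarz gives $\sum_{j=1}^n2^{j\sigma}\|v_j^+\|_2\le C\sqrt n\,\mathcal E(v)$.

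If $q<2$, then $0<\sigma<\alpha/2$, and summing two geometric series gives
$$
\sum_{j\ge1}2^{j\sigma}\|v_j^+\|_2\le\sum_{j\in\mathbb Z}2^{j\sigma}\min\{\|v\|_2,\,C2^{-j\alpha/2}\mathcal E(v)\}\le C\|v\|_2^{1-2\sigma/\alpha}\mathcal E(v)^{2\sigma/\alpha}.
$$

In both cases the terms with $j\ge1$ contribute at most $C\Lambda_n^{1/q}h\|v\|_2^{2/q}\mathcal E(v)^{2-2/q}$. Young's inequality and $h\geq1$ finish the proof. ∎

**Proposition 5.** *Let $B$ be a vector field with $\|B(t)\|_\infty\le Kh(t)$. Suppose that $\nabla B$ and an $m\times m$ matrix field $A$ are $n$-admissible with constant $K$. Define $\phi_{s,t}(y)$ and $R_{s,t}(y)$ by*
$$
\partial_t\phi=B(t,\phi+Z_t),\qquad\partial_tR=A(t,\phi+Z_t)R,\qquad\phi_{s,s}(y)=y,\quad R_{s,s}(y)=I .
$$
*Then, for every $p\in[1,\infty)$, every unit cube $Q$ and all $0\le s\le t\le1$,*
$$
\int_Q\mathbb E|R_{s,t}(y)|^p\,dy\le C\exp\Big(C\Lambda_n\int_s^th^q\,dr\Big). \tag{3}
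$$
*The constant depends only on $p,m,K,d,\alpha,q,\|h\|_{L^1}$ and the law of $Z$.*

*Proof.* Put
$$
\bar X_{s,t}(x)=\phi_{s,t}(x-Z_s)+Z_t,\qquad \bar R_{s,t}(x)=R_{s,t}(x-Z_s).
$$
These fields depend only on the increments of $Z$ on $[s,t]$, so they are independent of $Z_s$. Since (3) is uniform in $Q$, it suffices to prove it for $\bar R$.

*Step 1: the energy estimate.* Fix $t$ and $f\in\bigcap_kH^k(\mathbb R^d;\mathbb R^m)$. Set
$$
U_s(x)=\bar R_{s,t}(x)^{\mathsf T}f(\bar X_{s,t}(x)),\qquad v_s=\mathbb EU_s,\qquad\mathcal B_r=B(r)\cdot\nabla+A(r)^{\mathsf T}.
$$
The fields $\bar R$, $\nabla\bar X$, $(\nabla\bar X)^{-1}$ and their spatial derivatives have deterministic bounds, which depend on $n$. So $U_s$ and $v_s$ are bounded in every $H^k$, uniformly in $s$ and $\omega$.

For each path of $Z$, the function $u_s(y)=U_s(y+Z_s)=R_{s,t}(y)^{\mathsf T}f(\phi_{s,t}(y)+Z_t)$ solves the backward transport system
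$$
-\partial_su=B(s,y+Z_s)\cdot\nabla u+A(s,y+Z_s)^{\mathsf T}u.
$$
Integrate this and put $y=x-Z_s$ to get
$$
U_s(x)=f(x+Z_t-Z_s)+\int_s^t(\mathcal B_rU_r)(x+Z_r-Z_s)\,dr .
$$
The field $U_r$ is independent of $Z_r-Z_s$. Therefore
$$
v_s=P_{t-s}f+\int_s^tP_{r-s}\mathcal B_rv_r\,dr,
$$
where $P_r$ is the Fourier multiplier $e^{-r\psi}$.

We have $|\psi(\xi)|\le C(1+|\xi|^2)$, and $r\mapsto\|\mathcal B_rv_r\|_{H^2}$ is integrable. Hence $s\mapsto v_s$ is absolutely continuous in $L^2$, with $-\partial_sv=-\psi(D)v+\mathcal B_sv$. Integration by parts, (H) and Lemma 4 give
$$
-\frac12\frac d{ds}\|v_s\|_2^2=-\int\operatorname{Re}\psi\,|\hat v_s|^2+\int\big\langle(A^{\mathsf T}-\tfrac12(\operatorname{div}B)I)v_s,v_s\big\rangle\le C\Lambda_nh(s)^q\|v_s\|_2^2 .
$$
By Gronwall's inequality,
$$
\|v_s\|_2\le\exp\Big(C\Lambda_n\int_s^th^q\Big)\|f\|_2. \tag{4}
$$

*Step 2: tensor powers.* We may assume that $p$ is an integer. The matrix $R^{\otimes2p}$ solves an equation of the same form as $R$, with the $n$-admissible coefficient $\sum I\otimes\dots\otimes A\otimes\dots\otimes I$. For the Hilbert–Schmidt norm, $|R|^{2p}$ is a fixed linear combination of the entries of $R^{\otimes2p}$.

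Let $x_0$ be the centre of $Q$ and let $w(x)=(1+|x-x_0|^2)^{-d}$. Apply (4) to the tensor power, with $f$ equal to $w$ times a basis vector. This yields
$$
\big\|\mathbb E\big[|\bar R_{s,t}|^{2p}w(\bar X_{s,t})\big]\big\|_{L^2(\mathbb R^d)}\le C\exp\Big(C\Lambda_n\int_s^th^q\Big). \tag{5}
$$

*Step 3: bounded jumps.* By Cauchy–Schwarz,
$$
\Big(\int_Q\mathbb E|\bar R_{s,t}|^p\Big)^2\le\int_Q\mathbb E\big[|\bar R_{s,t}|^{2p}w(\bar X_{s,t})\big]\cdot\int_Q\mathbb E\big[w(\bar X_{s,t})^{-1}\big].
$$
The first factor is controlled by (5). If $Z$ has bounded jumps, it has moments of all orders. Since $|\bar X_{s,t}(x)-x|\le K\|h\|_{L^1}+|Z_t-Z_s|$, the second factor is then bounded uniformly in $Q,s,t$.

*Step 4: the general case.* Write $Z=Z^{(1)}+Z^{(2)}$, where $Z^{(2)}$ is the independent compound Poisson process of jumps larger than $1$. The process $Z^{(1)}$ satisfies (H) with a larger $C_0$.

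Fix $s$ and condition on $Z^{(2)}$. Then $\bar R_{s,t}$ is the corresponding field for the noise $Z^{(1)}$ and the coefficients $(B,A)(r,\,\cdot+Z^{(2)}_r-Z^{(2)}_s)$. These coefficients satisfy the assumptions with the same $K$. So Step 3 applies, with constants independent of $Z^{(2)}$. ∎

## 3. Proof of Theorem 1

A function $X$ solves (1) if and only if $y=X-Z$ solves the Carathéodory equation
$$
\dot y_t=b(t,y_t+Z_t) \tag{6}
$$
with $y_s=x-Z_s$. For every path of $Z$ and every initial condition, (6) has a solution on all of $[0,1]$. Let $\phi^n_{s,t}$ be the flow of (6) with $b^n$ in place of $b$.

We use Morrey's inequality in the following scaled form. Let $D\subset\mathbb R^k$ be a box, $p>k$, $0\le\gamma<1-k/p$ and $\lambda\ge1$. Then
$$
\|F\|_{C^\gamma(D)}\le C\lambda^{\gamma+k/p}\big(\|F\|_{L^p(D)}+\lambda^{-1}\|\nabla F\|_{L^p(D)}\big), \tag{7}
$$
with $C$ independent of $\lambda$ and of the position of $D$. This follows by applying the usual inequality on sub-boxes of size comparable to $1/\lambda$.

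### Part (i)

Let $J=\nabla\phi^n_{r,t}$ and $H=2^{-n}\nabla^2\phi^n_{r,t}$. With coefficients evaluated at $(t,\phi^n_{r,t}+Z_t)$,
$$
\partial_tJ=\nabla b^n\,J,\qquad\partial_tH=\nabla b^n\,H+2^{-n}\nabla^2b^n(J,J).
$$
So $(J,J\otimes J,H)$ solves a closed linear system with a fixed deterministic initial value. By (2), its coefficient matrix is $n$-admissible, with a constant independent of $n$. Proposition 5 and (7), with $\gamma=0$ and $\lambda=2^n$, give
$$
\mathbb E\sup_Q|\nabla\phi^n_{r,t}|\le C_p2^{nd/p}\exp\Big(C_p(n+1)\int_r^th^q\Big).
$$
Fix $p>4d/\beta$. Then choose $\delta>0$ such that $C_p\int_r^th^q\le\frac\beta4\log2$ whenever $0\le t-r\le\delta$. For such $r,t$ and every $M\in\mathbb N$,
$$
\mathbb E\sup_{|y|\le M}|\nabla\phi^n_{r,t}(y)|\le C_M2^{n\beta/2}.
$$
Define
$$
\epsilon_n(t,M)=2^{-n\beta}\int_{(t-\delta)^+}^th(r)\sup_{|y|\le M}|\nabla\phi^n_{r,t}(y)|\,dr .
$$
Then $\sum_n\mathbb E\,\epsilon_n(t,M)<\infty$. So there is an event of probability one on which $\epsilon_n(t,M)\to0$ for all rational $t$ and all $M$. We work on this event.

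Let $y$ be any solution of (6) on any interval $[s,1]$, and take $M\ge\sup|y|$. Differentiating $r\mapsto\phi^n_{r,t}(y_r)$ gives
$$
y_t-\phi^n_{s,t}(y_s)=\int_s^t\nabla\phi^n_{r,t}(y_r)\,(b-b^n)(r,y_r+Z_r)\,dr .
$$
For rational $t\in[s,(s+\delta)\wedge1]$, the right side has norm at most $C\epsilon_n(t,M)$, by (2). Thus $y_t=\lim_n\phi^n_{s,t}(y_s)$ is determined by $y_s$. By continuity and iteration, forward uniqueness holds for all initial conditions simultaneously.

For backward uniqueness, put $\hat Z_t=Z_{(1-t)-}-Z_{1-}$, with $Z_{0-}=0$. This is a Lévy process on $[0,1]$ with exponent $\psi(-\xi)$, so it satisfies (H). If $y$ solves (6), then $y_{1-t}+Z_{1-}$ solves (6) with noise $\hat Z$ and drift $-b(1-t,\cdot)$. So backward uniqueness also holds almost surely.

Hence (6) defines a two-sided flow $\phi_{s,t}$ with $\phi_{s,t}^{-1}=\phi_{t,s}$. Solutions of (6) and of its approximations satisfy $|\dot y|\le Ch$, so they are equicontinuous. Uniqueness and the Arzelà–Ascoli theorem now show that $\phi$ is jointly continuous and that $\phi^n\to\phi$ locally uniformly. Therefore
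$$
X_{s,t}(x)=\phi_{s,t}(x-Z_s)+Z_t
$$
is a flow of homeomorphisms. It is adapted, being an almost sure limit of adapted processes. ∎

### Part (ii)

Fix $0<\gamma<\beta-\beta_*$. Since $\beta_*$ is continuous in $q$, we may decrease $q$ slightly and assume that $q<2$ and $\gamma<\varepsilon$. Then $\Lambda_n=1$.

For $n\ge1$ and $\theta\in[0,1]$, let $\phi^{n,\theta}$ be the flow from time $0$ for the drift $B=b^{n-1}+\theta\Delta_nb$. Put
$$
J=\nabla\phi^{n,\theta},\qquad H=2^{-n(1-\varepsilon)}\nabla J,\qquad Y=2^{n(1+\varepsilon)}\partial_\theta\phi^{n,\theta},\qquad G=2^{n\varepsilon}\partial_\theta J .
$$
These satisfy
$$
\begin{aligned}
\partial_tJ&=\nabla B\,J,\\
\partial_tH&=\nabla B\,H+2^{-n(1-\varepsilon)}\nabla^2B(J,J),\\
\partial_tY&=\nabla B\,Y+2^{n(1+\varepsilon)}\Delta_nb,\\
\partial_tG&=\nabla B\,G+2^{-n}\nabla^2B(Y,J)+2^{n\varepsilon}(\nabla\Delta_nb)J .
\end{aligned}
$$
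By (2), every coefficient here is $n$-admissible, uniformly in $n$ and $\theta$. The vector
$$
(1,\ J,\ Y,\ J\otimes J,\ Y\otimes J,\ H,\ G)
$$
solves a closed linear system whose entries are linear combinations of these coefficients. The transpose of $J^{-1}$ solves a linear system with coefficient $-(\nabla B)^{\mathsf T}$. Proposition 5 gives, for every $p$,
$$
\sup_{n,\theta,t,Q}\int_Q\mathbb E\big(|J|+|J^{-1}|+|H|+|G|\big)^p\,dy<\infty. \tag{8}
$$

Write $J_n=\nabla\phi^n_{0,t}$ and use the time variable $\tau=\int_0^th$. In this variable $J_n$ is Lipschitz, and
$$
|\partial_\tau J_n|\le C2^{n(1-\beta)}|J_n|\le C2^{n(1-\varepsilon)}|J_n|.
$$
Let $D=[0,\|h\|_{L^1}]\times Q$ and $F_n=J_n-J_{n-1}=2^{-n\varepsilon}\int_0^1G\,d\theta$. By (8),
$$
\|F_n\|_{L^p(\Omega\times D)}+2^{-n}\|\nabla_{\tau,y}F_n\|_{L^p(\Omega\times D)}\le C_p2^{-n\varepsilon}. \tag{9}
$$
The same bound holds for $\tilde F_n=J_n^{-1}-J_{n-1}^{-1}$. This follows from Hölder's inequality and the identities $\tilde F_n=-J_n^{-1}F_nJ_{n-1}^{-1}$ and $\partial(J_n^{-1})=-J_n^{-1}(\partial J_n)J_n^{-1}$.

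For large $p$, inequality (7) now gives
$$
\big\|\,\|F_n\|_{C^\gamma(D)}+\|\tilde F_n\|_{C^\gamma(D)}\big\|_{L^p(\Omega)}\le C_p2^{-n(\varepsilon-\gamma-(d+1)/p)} .
$$
The right side is summable and does not depend on $Q$. The fields $J_0^{\pm1}$ have deterministic Lipschitz bounds. So $J_n$ and $J_n^{-1}$ converge in $C^\gamma(D)$, almost surely and in $L^p(\Omega)$.

It follows that almost surely every $\phi_{0,t}$ is $C^1$, with an invertible and jointly continuous derivative that satisfies the stated moment bound. By (i), $\phi_{0,t}$ is a $C^1$ diffeomorphism. So is $\phi_{s,t}=\phi_{0,t}\circ\phi_{0,s}^{-1}$, and hence so is $X_{s,t}$. ∎

## 4. Proof of Theorem 2

From now on $d\ge2$, $\alpha\in(0,2)$, and $Z$ is non-degenerate symmetric $\alpha$-stable.

### 4.1. Estimates for the noise

For $r,\tau>0$,
$$
\mathbb P\Big(\sup_{t\le\tau}|Z_t|\ge r\Big)\le C\tau r^{-\alpha},\qquad
\mathbb P\Big(\inf_{t\ge\tau}|Z_t|\le r\Big)\le C(r\tau^{-1/\alpha})^{d-\alpha}. \tag{10}
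$$
The first bound follows from Lévy's maximal inequality and the stable tail estimate.

For the second, note that the density of $Z_t$ is at most $Ct^{-d/\alpha}$. So the expected time spent in $\{|x|\le3r\}$ after time $\tau$ is at most $Cr^d\tau^{1-d/\alpha}$. By the strong Markov property and scaling, this expected time is at least $cr^\alpha$ times the probability of entering $\{|x|<2r\}$ after time $\tau$.

The next lemma shows that an oscillatory integral of $Z$ remains random after conditioning on the endpoint of the path.

**Lemma 6.** *Let $\mathbf n$ be a coordinate vector, let $N,\tau>0$, and put $\zeta=\int_0^\tau e^{iN\mathbf n\cdot Z_r}dr$. Then $\mathbb E|\zeta|^2\le C\tau N^{-\alpha}$. Moreover, for every $w\in\mathbb C$ with $|w|\le N^\alpha$ and every Borel $g:\mathbb R^d\to\mathbb C$ with $|g|\le1$,*
$$
\big|\mathbb E\big[e^{i\operatorname{Im}(w\zeta)}g(Z_\tau)\big]\big|\le C\exp(-c|w|^2\tau N^{-\alpha}). \tag{11}
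$$

*Proof.* The first claim follows from $\mathbb E|\zeta|^2=\int_0^\tau\!\int_0^\tau e^{-|r-r'|\psi(N\mathbf n)}dr\,dr'$.

For (11), scaling reduces us to $N=1$ and $w=\lambda e^{i\theta}$ with $0\le\lambda\le1$. Put
$$
L_r=\mathbf n\cdot Z_r,\qquad I_\theta=\int_0^1\sin(L_r+\theta)\,dr,\qquad V(\theta)=\mathbb E\operatorname{Var}(I_\theta\mid Z_1).
$$

We first show that $V(\theta)>0$. If $V(\theta)=0$, then $I_\theta$ is almost surely a function of $Z_1$. The reversed path $(Z_1-Z_{(1-r)-})_{r\le1}$ has the same law and the same endpoint as $Z$. Therefore, almost surely,
$$
\int_0^1\sin(L_r+\theta)\,dr=\int_0^1\sin(L_1-L_r+\theta)\,dr. \tag{12}
$$
Choose $z$ with $\sin(z+\theta)\ne\sin\theta$. The symmetric stable process $L$ has positive small-ball probabilities, and its increments are independent and have full support. So for each small $\eta>0$ there is positive probability that $|L|\le\eta$ on $[0,\frac14-\eta]$ and $|L-z|\le3\eta$ on $[\frac14,1]$. On this event the two sides of (12) differ by $\frac12(\sin(z+\theta)-\sin\theta)+O(\eta)$, a contradiction.

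Since $V$ is continuous and periodic, $\inf_\theta V(\theta)>0$.

Next let $I$ be a random variable with values in $[-1,1]$, and let $I'$ be an independent copy. Since $\cos x\le1-x^2/3$ for $|x|\le2$,
$$
|\mathbb Ee^{i\lambda I}|=\big(\mathbb E\cos\lambda(I-I')\big)^{1/2}\le1-\tfrac13\lambda^2\operatorname{Var}I .
$$
Applying this conditionally on $Z_1$ gives $|\mathbb E[e^{i\lambda I_\theta}g(Z_1)]|\le e^{-c\lambda^2}$, uniformly in $\theta$ and $|g|\le1$. Thus the contraction semigroup
$$
T_tg(x)=\mathbb E\Big[\exp\Big(i\lambda\int_0^t\sin(\mathbf n\cdot(x+Z_r))\,dr\Big)g(x+Z_t)\Big]
$$
on bounded Borel functions satisfies $\|T_1\|\le e^{-c\lambda^2}$. Hence $\|T_\tau\|\le e^{-c\lambda^2\lfloor\tau\rfloor}\le e^ce^{-c\lambda^2\tau}$. Evaluating at $x=\theta\mathbf n$, with $g$ translated accordingly, proves (11). ∎

We also need an elementary inequality. For a real random variable $\Theta$, an event $\mathcal A$ and an integer $M\ge2$,
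$$
\mathbb P\big(\mathcal A\cap\{|e^{i\Theta}-1|\le1/M\}\big)\le\frac4M+4\max_{1\le m<M}\big|\mathbb E[\mathbf 1_{\mathcal A}e^{im\Theta}]\big|. \tag{13}
$$
Indeed, $|e^{i\Theta}-1|\le1/M$ implies $4\,|M^{-1}\sum_{l=0}^{M-1}e^{il\Theta}|^2\ge1$, and (13) follows by expanding the square.

### 4.2. The drift

Let $\rho(u)=e^{-u^2}$. Define times, radii, frequencies and amplitudes by
$$
t_k=\rho(k)^\alpha,\qquad s_k=\rho(k+\tfrac12)^\alpha,\qquad r_k^-=\rho(k+\tfrac34),\qquad r_k^+=\rho(k+\tfrac14),
$$
$$
N_k=e^{k^3},\qquad a_k=e^{5k^2}N_k^{-(1-\alpha/2)} .
$$
For large $k$, choose a smooth function $\chi_k:\mathbb R^d\to[0,1]$ that is supported in $\{r_k^-\le|x|\le r_k^+\}$, equals $1$ on $\{2r_k^-\le|x|\le r_k^+/2\}$, and satisfies $\|\nabla\chi_k\|_\infty\le C/r_k^-$. Put $\eta_k=a_k\|\nabla\chi_k\|_\infty$.

Fix $k_0$ so large that, for $k\ge k_0$,
$$
a_{k+1}\le a_k\le r_{k+1}^+/2,\qquad10r_k^-\le r_k^+,\qquad t_{k+1}<s_k<2s_k<t_k/2,\qquad\eta_k\le1 .
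$$
Let $\mathbf n_k$ be the first coordinate vector for odd $k$ and the second for even $k$. Thus $\mathbf n_k\perp\mathbf n_{k-1}$. Define
$$
b=\sum_{k\ge k_0}b_k,\qquad b_k(x)=a_k\,\chi_k(x)\,\sin(N_k\,\mathbf n_k\cdot x)\,\mathbf n_{k-1}. \tag{14}
$$
The supports of the $b_k$ are disjoint and accumulate only at $0$, so $b$ is smooth away from $0$. Also $\|b_k\|_{C^\beta}\le Ca_kN_k^\beta$, which is summable for every $\beta<1-\alpha/2$. So $b$ has the regularity claimed in Theorem 2.

For $k>k_0$, let $E_k$ be the event that all of the following hold:

- $|Z_t|\le r_{k-1}^-/2$ for $t\le t_k$;
- $|Z_t|\ge2r_j^+$ for $t\in[t_j/2,t_k]$ and $j\in\{k,k+1\}$;
- $3r_k^-\le|Z_t|\le r_k^+/3$ for $t\in[s_k,2s_k]$.

Since $\rho(u+\frac14)/\rho(u)\le e^{-u/2}$, the bounds (10) give
$$
\mathbb P(E_k^c)\le Ce^{-ck}. \tag{15}
$$

Let $X$ be any solution on $[0,t_k]$ started from $0$, and suppose that $E_k$ occurs. As long as $|X_t-Z_t|\le a_k$, we have $|X_t|<r_{k-1}^-$ and hence $|b(X_t)|\le a_k$. Since $X-Z$ is continuous and $t_k<1$, it follows that $|X-Z|\le a_k$ on all of $[0,t_k]$. Consequently, on $E_k$,
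$$
\begin{aligned}
b(X_t)&=b_k(X_t)&&\text{for }t\in[t_{k+1},t_k],\\
\chi_k(X_t)&=1&&\text{for }t\in[s_k,2s_k],\\
b(X_t)&=0&&\text{for }t\in[t_k/2,t_k].
\end{aligned} \tag{16}
$$

Let $\Phi_k$ be the solution map from time $2s_k$ to time $t_k$ for the smooth drift $b_k$. It depends only on the increments of $Z$ after time $2s_k$.

Consider two solutions for the drift $b_k$ whose starting points differ by $u\mathbf n_{k-1}$. At later times they differ by $u_t\mathbf n_{k-1}$ for some scalar $u_t$. They have the same sine factor in (14), so $|\dot u_t|\le\eta_k|u_t|$. Therefore
$$
|\Phi_k(x+u\mathbf n_{k-1})-\Phi_k(x)-u\mathbf n_{k-1}|\le2\eta_k|u|\qquad(x\in\mathbb R^d,\ u\in\mathbb R). \tag{17}
$$

### 4.3. There is no strong solution

Suppose that $X$ is a strong solution on $[0,T]$ with $X_0=0$. Then $X$ is almost surely a measurable, non-anticipating functional of $Z$. We will resample the noise on a very short initial interval and show that the effect on $X$ does not vanish as the interval shrinks.

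Fix a large integer $\ell>k_0$ with $t_\ell\le T$, and let $n>\ell+1$. Let $\tilde Z$ be an independent copy of $Z$, and set
$$
Z'_t=\tilde Z_{t\wedge t_n}+Z_{t\vee t_n}-Z_{t_n}.
$$
Let $X'$ and $E_k'$ be obtained from $Z'$ in the same way that $X$ and $E_k$ are obtained from $Z$. Then $(X',Z')$ has the same law as $(X,Z)$, and the two noises have the same increments after time $t_n$.

For $\ell\le k\le n-1$, put
$$
\Theta_k=N_k\,\mathbf n_k\cdot(X_{t_{k+1}}-X'_{t_{k+1}}),\qquad\delta_k=|e^{i\Theta_k}-1|,\qquad\mathcal A_k=\{\delta_k>2^{-k}\}.
$$
Thus $\mathcal A_k$ says that the two solutions meet the $k$th shear with separated phases. All constants below are independent of $k$, $\ell$ and $n$.

*Step 1: the phases are initially separated.* By (16), on $E_n$ we have
$$
X_{t_n}=X_{t_n/2}+(Z_{t_n}-Z_{t_n/2}).
$$
The last increment is independent of $(X_{t_n/2},X'_{t_n})$, because $X'_{t_n}$ is a function of $\tilde Z$. So for every integer $m\ge1$,
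$$
|\mathbb Ee^{im\Theta_{n-1}}|\le2\mathbb P(E_n^c)+\exp(-ct_nN_{n-1}^\alpha)\le Ce^{-cn}.
$$
By (13) with $M=2^{n-1}$,
$$
\mathbb P(\mathcal A_{n-1}^c)\le Ce^{-cn}. \tag{18}
$$

*Step 2: separation passes to the next scale.* We claim that
$$
\mathbb P(\mathcal A_k\cap\mathcal A_{k-1}^c)\le Ce^{-ck}\qquad(\ell<k\le n-1). \tag{19}
$$
Put
$$
S=Z_{2s_k}-Z_{s_k},\qquad\zeta=\int_{s_k}^{2s_k}e^{iN_k\mathbf n_k\cdot(Z_r-Z_{s_k})}dr,
$$
$$
\theta=N_k\,\mathbf n_k\cdot(X_{t_{k+1}}+Z_{s_k}-Z_{t_{k+1}}),\qquad\theta'=\theta-\Theta_k .
$$
The field $b_k$ has no $\mathbf n_k$ component. So by (16), on $E_k$,
$$
X_{t_k}=\Phi_k\big(X_{s_k}+S+a_k\operatorname{Im}(e^{i\theta}\zeta)\,\mathbf n_{k-1}\big).
$$
On $E_k'$ the same formula holds for $X'$ and $\theta'$, with the same $\Phi_k$, $S$ and $\zeta$. Define
$$
\Theta^*=N_{k-1}\,\mathbf n_{k-1}\cdot\big[\Phi_k(X_{s_k}+S)-\Phi_k(X'_{s_k}+S)\big]+N_{k-1}a_k\operatorname{Im}\big((e^{i\theta}-e^{i\theta'})\zeta\big).
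$$
By (17), $|\Theta_{k-1}-\Theta^*|\le4N_{k-1}a_k\eta_k|\zeta|$ on $E_k\cap E_k'$.

We have $\eta_k\le Ca_ke^{(k+1)^2}$, and Lemma 6 gives $\mathbb E|\zeta|\le CN_k^{-\alpha/2}$. Hence, for $1\le m\le2^k$,
$$
\begin{aligned}
\mathbb E|e^{im\Theta_{k-1}}-e^{im\Theta^*}|
&\le4\mathbb P(E_k^c)+C2^ke^{(k+1)^2}a_k^2N_k^{1-\alpha/2}\\
&=4\mathbb P(E_k^c)+C2^ke^{(k+1)^2+10k^2-(1-\alpha/2)k^3}\le Ce^{-ck}.
\end{aligned} \tag{20}
$$

Let $\mathcal G$ be the completed $\sigma$-field generated by $\tilde Z$, by $Z$ on $[0,s_k]$, and by the increments of $Z$ after time $2s_k$. It is independent of the increments of $Z$ on $[s_k,2s_k]$. The objects $X_{s_k}$, $X'_{s_k}$, $\theta$, $\theta'$, $\Phi_k$ and $\mathcal A_k$ are all $\mathcal G$-measurable. So, conditionally on $\mathcal G$,
$$
e^{im\Theta^*}=g(S)\,e^{i\operatorname{Im}(w\zeta)},\qquad w=mN_{k-1}a_k(e^{i\theta}-e^{i\theta'}),
$$
where $w$ is a fixed number and $g$ is a fixed function with $|g|=1$.

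Here $|w|=mN_{k-1}a_k\delta_k$. If $\ell$ is large enough, then
$$
|w|\le2^{k+1}e^{5k^2}N_k^{\alpha/2}\le N_k^\alpha .
$$
Since $N_{k-1}/N_k\ge e^{-3k^2}$, on $\mathcal A_k$ we also have
$$
|w|^2s_kN_k^{-\alpha}\ge4^{-k}(N_{k-1}/N_k)^2e^{10k^2}s_k\ge4^{-k}e^{4k^2-2(k+1)^2}\ge k .
$$
Lemma 6 therefore gives $|\mathbb E[\mathbf 1_{\mathcal A_k}e^{im\Theta^*}]|\le Ce^{-ck}$. Combining this with (20), and with (13) for $M=2^{k-1}$, proves (19).

*Step 3: the contradiction.* By (18) and (19), we can fix $\ell$ so large that
$$
\mathbb P(\delta_\ell\le2^{-\ell})\le C\sum_{k>\ell}e^{-ck}\le\tfrac12\qquad\text{for all }n>\ell+1. \tag{21}
$$

On the other hand, $\delta_\ell=|F(Z)-F(Z')|$, where the bounded functional $F(Z)=\exp(iN_\ell\,\mathbf n_\ell\cdot X_{t_{\ell+1}})$ does not depend on $n$. The $\sigma$-fields $\mathcal H_n=\sigma(Z_t-Z_{t_n}:t\ge t_n)$ increase and generate $\sigma(Z)$, because $Z_{t_n}\to0$. Since $Z$ and $Z'$ have the same law and the same increments after $t_n$, martingale convergence gives
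$$
\|\delta_\ell\|_{L^2}\le2\,\big\|F(Z)-\mathbb E[F(Z)\mid\mathcal H_n]\big\|_{L^2}\longrightarrow0\qquad(n\to\infty).
$$
This contradicts (21). So no strong solution exists.

### 4.4. Weak existence and failure of pathwise uniqueness

The drift $b$ is bounded and uniformly continuous. Approximate it uniformly by smooth drifts, with solutions $X^{(j)}$. The paths $X^{(j)}-Z$ are uniformly Lipschitz, so the laws of $(X^{(j)}-Z,Z)$ are tight in $C([0,1])\times D([0,1])$. Both the integral equation and the independence of future noise increments from the past pass to the limit. So a weak solution exists.

By the Yamada–Watanabe theorem, in the general form of [K], weak existence and pathwise uniqueness together imply strong existence. Hence pathwise uniqueness fails. ∎

## 5. Proof of Corollary 3

Sufficiency in both parts is Theorem 1. Write $Z^1$ for the first coordinate of $Z$.

**Necessity in (a).** For $q\ge2$ this is Theorem 2. For $q<2$ we use the known Peano-type example of [TTW, GG, TW], and include its short proof.

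Let $\beta<\beta_*$. We can choose $\kappa\in(0,1/q)$ such that $\mu:=(1-\kappa)/(1-\beta)<1/\alpha$. Put
$$
f(u)=\operatorname{sgn}(u)(|u|\wedge1)^\beta,\qquad b(t,x)=t^{-\kappa}f(x_1)\,\mathbf n_1 .
$$
Then $b\in L^qC^\beta$. Since $f$ is nondecreasing and $f\le1$, the iterates
$$
y^0_t=\int_0^tr^{-\kappa}dr,\qquad y^{j+1}_t=\int_0^tr^{-\kappa}f(y^j_r+Z^1_r)\,dr
$$
decrease to an adapted limit $y^+$. The process $Z+y^+\mathbf n_1$ solves (1) from $0$.

Choose $a\in(0,1)$ with $(a/2)^\beta\ge a\mu$. By (10) and the Borel–Cantelli lemma, $|Z_t|\le at^\mu/2$ on a random interval $[0,T_0]$ with $T_0>0$ almost surely. We have $y_t^0\ge at^\mu$ and $1-\kappa+\mu\beta=\mu$. Induction then gives $y^j_t\ge at^\mu$ on $[0,T_0]$ for every $j$, so $y_t^+\ge at^\mu$ there.

Starting the iteration from $-y^0$ gives a second strong solution, with $y^-_t\le-at^\mu$ on $[0,T_0]$. So pathwise uniqueness fails.

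**Necessity in (b).** It suffices to find $b\in C^{1-\alpha/2}$ whose flow is not $C^1$. Take the Weierstrass shear
$$
b(x)=\sum_{j\ge1}2^{-j(1-\alpha/2)}\sin(2^jx_1)\,\mathbf n_2 .
$$
The second coordinate of $X_{0,1}(x)-x-Z_1$ is the periodic function
$$
\sum_{j\ge1}2^{-j}\operatorname{Im}\big(e^{i2^jx_1}W_j\big),\qquad W_j=2^{j\alpha/2}\int_0^1e^{i2^jZ^1_r}dr .
$$
If this function is Lipschitz, the Riemann–Lebesgue lemma applied to its derivative gives $W_j\to0$.

By Lemma 6, $\limsup_j|\mathbb Ee^{iu\operatorname{Im}W_j}|\le Ce^{-cu^2}$ for every real $u$. Average over a centred Gaussian $u$ of variance $M^2$ and use Fatou's lemma:
$$
\mathbb P(W_j\to0)\le\liminf_j\mathbb E\,e^{-M^2(\operatorname{Im}W_j)^2/2}\le C/M .
$$
Letting $M\to\infty$ shows that, almost surely, $X_{0,1}$ is not even locally Lipschitz. ∎
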